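\documentclass[11pt, oneside]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n_{\mathbb{C}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Dbar}{\overline{\mathcal{D}}}
\newcommand{\frg}{\mathfrak{g}}
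\newcommand{\frl}{\mathfrak{l}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\Hcb}{\mathrm{H}_{\mathrm{cb}}}
\newcommand{\Linf}{\mathrm{L}^{\infty}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Boundary maps and rigidity for maximal cocycles]{Boundary maps and rigidity for maximal cocycles into the isometries of Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Gamma<\PU(n,1)$ be a lattice acting ergodically on a probability space $(\Omega,\mu)$ and preserving $\mu$. We prove that every maximal cocycle $\Gamma\times\Omega\to\PU(p,\infty)$ has a boundary map into the space of maximal isotropic subspaces and is finitely reducible. This removes the boundary map hypothesis from a theorem of Sarti and Savini.

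For $n\geq2$ we classify maximal cocycles, both in $\PU(p,\infty)$ and in every adjoint simple Lie group of Hermitian type. Up to cohomology, they preserve a totally geodesic holomorphic copy of $\Hn$ and act on it through the lattice embedding. In particular, the rigidity of maximal representations, known for uniform lattices by work of Koziarz--Maubon and Chaput--Maubon, holds for all lattices.
\end{abstract}

\maketitle

\section{Introduction}

The Toledo invariant \cite{Tol89,BI07} attaches a real number to a representation of a lattice $\Gamma<\PU(n,1)$ in a Lie group of Hermitian type. It is bounded by the rank of the target, and the representations attaining this bound are called \emph{maximal}. For $n=1$ they are flexible \cite{BIW10}. For $n\geq2$ they are conjectured to come from the ambient Lie group, up to a compact centralizer (see the introduction of \cite{Poz15}). For targets of rank one this is due to Corlette \cite{Cor88}, Burger and Iozzi \cite{BI08}, and Koziarz and Maubon \cite{KM08}. For \emph{uniform} lattices it was proved with Higgs bundles by Koziarz and Maubon \cite{KM17} and by Chaput and Maubon \cite{CM17}. For arbitrary lattices, Pozzetti \cite[Theorem 1.3]{Poz15} described the maximal representations in $\SU(p,q)$ up to a possible factor of tube type in the Zariski closure of the image.

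The problem has since been extended in two directions. Duchesne, L\'ecureux and Pozzetti \cite[Theorem 1.1]{DLP23} considered the infinite dimensional symmetric space $\calX(p,\infty)$. They showed that a maximal representation in $\PU(p,\infty)$ is never Zariski dense, and that it preserves a finite dimensional totally geodesic subspace if $p\leq2$. In the other direction, representations are replaced by measurable cocycles. Rigidity of maximal cocycles was proved by Moraschini and Savini for the target $\PU(m,1)$ \cite{MS22}, and by Sarti and Savini for Zariski dense cocycles in $\SU(p,q)$ \cite{SS22}. The latter paper suggests that the conjecture should hold for all maximal cocycles.

The two directions meet in \cite{SS25}, which is our starting point. There Sarti and Savini prove that a maximal cocycle in $\PU(p,\infty)$ is finitely reducible, \emph{provided that} it has a boundary map into the space $\calI_p$ of isotropic $p$-planes \cite[Theorem 3]{SS25}. They obtain such a map, and a rigidity statement, when $p=1$ \cite[Theorem 4]{SS25}. We use \emph{finitely reducible} in the sense established by their proof: some cohomologous cocycle preserves a standard copy of $\calX(p,q)$ with $q<\infty$.

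Our first result is that the proviso always holds. By a \emph{Hermitian target} we mean either $\PU(p,\infty)$ or the identity component of the isometry group of an irreducible finite dimensional Hermitian symmetric space of non-compact type. We write $\calX$ for the symmetric space, $r$ for its rank and $\calS$ for its Shilov boundary, with $\calS=\calI_p$ for $\calX(p,\infty)$. Metrics have minimal holomorphic sectional curvature $-1$. Lattices may be non-uniform and may have torsion, and actions on probability spaces preserve the measure.

\begin{introthm}\label{thm_boundary}
Let $n\geq1$, let $\Gamma<\PU(n,1)$ be a lattice and let $(\Omega,\mu)$ be an ergodic standard Borel probability $\Gamma$-space. Every maximal cocycle $\sigma:\Gamma\times\Omega\to H$ in a Hermitian target has a boundary map $\partial\Hn\times\Omega\to\calS$. If $H=\PU(p,\infty)$, then $\sigma$ is cohomologous to a cocycle preserving the standard copy of $\calX(p,np)$.
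\end{introthm}

The proof does not use the visual boundary of $\calX(p,\infty)$. We work with the weakly compact space of non-negative $p$-planes, to which we extend the Bergman cocycle. Amenability gives an equivariant family of probability measures on this space, and maximality forces them to be Dirac masses at isotropic planes.

For $n\geq2$ we replace finite reducibility with a classification, which is our main theorem. A \emph{maximal embedding} is a holomorphic map $f:\Hn\to\calX$ which multiplies all distances by $\sqrt r$. Such a map is totally geodesic.

\begin{introthm}\label{thm_rigidity}
Let $\Gamma$ and $\Omega$ be as in Theorem \ref{thm_boundary}, with $n\geq2$, and let $H$ be a Hermitian target. A measurable cocycle $\sigma:\Gamma\times\Omega\to H$ is maximal if and only if there are a maximal embedding $f:\Hn\to\calX$ and a cocycle $\sigma'$ cohomologous to $\sigma$ such that
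\[
\sigma'(\gamma,\omega)\circ f=f\circ\gamma
\]
for every $\gamma\in\Gamma$ and almost every $\omega\in\Omega$. In this case $\calX$ is not of tube type.

If $\sigma$ is maximal and $H=\PU(p,q)$ with $p\leq q\leq\infty$, then $q\geq np$. Moreover, there is an orthogonal decomposition $\C^{p,q}=(\C^{1,n}\otimes\C^p)\oplus\calH'$ in which almost every $\sigma'(\gamma,\omega)$ is represented by an operator
\[
(\widetilde\gamma\otimes v)\oplus v',
\]
where $\widetilde\gamma\in\Un(1,n)$ lifts $\gamma$, $v\in\Un(p)$ and $v'$ is a unitary operator of $\calH'$.
\end{introthm}

When $\Omega$ is a point, this proves the conjecture on maximal representations. To our knowledge it was open for non-uniform lattices and targets of higher rank.

\begin{introcor}\label{cor_representations}
Let $n\geq2$, let $\Gamma<\SU(n,1)$ be any lattice and let $H$ be a finite dimensional Hermitian target. Every maximal representation $\rho:\Gamma\to H$ admits an equivariant maximal embedding $\Hn\to\calX$. Moreover $\rho(\gamma)=\rho_0(\gamma)\rho_1(\gamma)$, where $\rho_0:\SU(n,1)\to H$ is a continuous homomorphism and $\rho_1$ is a homomorphism of $\Gamma$ into a compact group centralizing the image of $\rho_0$.
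\end{introcor}

The arguments of \cite{BI08,Poz15,DLP23,SS22,SS25} rest on the fact that the boundary map sends chains to chains. This incidence condition says nothing when the target is of tube type. We prove instead that maximality determines the pullback of the Bergman cocycle on almost \emph{all} triples, through a statement which involves no target group. Let $\calZ_1$ be the set of alternating cocycles of norm at most one in $\Linf((\partial\Hn)^3)$, with the weak-$*$ topology. It contains the Cartan angular invariant $c$.

\begin{introthm}\label{thm_cartan}
Let $n\geq2$. The Dirac mass at $c$ is the only $\PU(n,1)$-invariant Borel probability measure on $\calZ_1$ with barycenter $c$. In particular, for any lattice $\Gamma<\PU(n,1)$, the restriction of the bounded K\"ahler class is the only class of norm at most one in $\Hb^2(\Gamma;\R)$ whose transfer is the bounded K\"ahler class.
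\end{introthm}

To prove Theorem \ref{thm_cartan} we average the cocycles against smooth test functions. The averages are smooth, and their Hessians at a triple lying on a chain define signed measures on $\calZ_1$. The cocycle identity gives linear differential relations between these measures, and an averaging argument shows that they are $\PU(n,1)$-invariant. To deduce Theorem \ref{thm_rigidity}, we show that a measurable map which pulls the Bergman cocycle back to $rc$ is affine in Heisenberg coordinates. Neither step uses the earlier rigidity theorems.

\medskip

\paragraph{\textbf{Plan of the paper.}}
Section \ref{sec_boundary} deals with boundary maps. We describe the domains (Section \ref{sec_domains}), extend the Bergman cocycle to their closures (Section \ref{sec_bergman}) and study its maximal triples (Section \ref{sec_siegel}). We then compute the Toledo invariant with measure-valued maps (Section \ref{sec_toledo}) and prove Theorem \ref{thm_boundary} (Section \ref{sec_proof_boundary}). Section \ref{sec_cartan} contains the proof of Theorem \ref{thm_cartan}. In Section \ref{sec_consequences} we derive Theorem \ref{thm_rigidity} and Corollary \ref{cor_representations}.

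\section{Existence of boundary maps and finite reducibility}\label{sec_boundary}

In this section we collect the facts we need about the targets, and we construct boundary maps. From now on $G$ stands for $\PU(n,1)$ or $\SU(n,1)$, since the proofs are the same for both groups. We put $B=\partial\Hn$ and write $B^{(k)}$ for the set of $k$-tuples of distinct points. Manifolds carry their Lebesgue measure class, and Hermitian products are linear in the first variable.

\subsection{Hermitian symmetric spaces}\label{sec_domains}

We identify $\calX$ with its Harish-Chandra realization $\calD$, a bounded convex circled domain. The group $H$ acts by homeomorphisms on the norm closure $\Dbar$, which contains $\calS$.

For $\calX(p,q)$, with $p\leq q\leq\infty$, write $\C^{p,q}=\C^p\oplus\calH_-$, where $\calH_-$ is a separable Hilbert space of dimension $q$ and the Hermitian form is $Q(a,v)=|a|^2-|v|^2$. Then $\calD$ is the open unit ball of $\Hom(\C^p,\calH_-)$ for the operator norm. Taking graphs identifies $\calD$, $\Dbar$ and $\calS=\{Z: Z^*Z=1\}$ with the sets of positive, non-negative and isotropic $p$-planes, respectively. An element $g=(g_{ij})\in\Un(p,q)$ acts by
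\begin{equation}\label{eq_moebius}
gZ=(g_{21}+g_{22}Z)(g_{11}+g_{12}Z)^{-1}.
\end{equation}
We give $H$ the Borel structure of the topology of pointwise convergence on $\calX$.

If $\calX$ has finite dimension, we set $\calY=\calS$. If $\calX=\calX(p,\infty)$, we let $\calY$ be $\Dbar$ with the weak topology of the separable Hilbert space $\Hom(\C^p,\calH_-)$. The weak and norm topologies have the same Borel sets. The next observation is classical in the theory of spaces with an indefinite metric; see Krein \cite{Kre64}.

\begin{lemma}\label{lem_compact}
The space $\calY$ is compact and metrizable, $H$ acts on it by homeomorphisms, and the orbit maps $H\to\calY$ are Borel.
\end{lemma}

\begin{proof}
Only $\calX(p,\infty)$ needs an argument. The set $\Dbar$ is closed, bounded and convex, hence weakly compact and metrizable. The $p\times p$ matrix $g_{11}+g_{12}Z$ is a weakly continuous function of $Z$. It is invertible for $Z\in\Dbar$, because a non-negative plane meets $\calH_-$ trivially. Thus \eqref{eq_moebius} is weakly continuous. Finally $gZ=\lim_{s\uparrow1}g(sZ)$ is a pointwise limit of continuous functions of $g$.
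\end{proof}

We will use the \emph{generic norm} $N(z,w)$ of $\calD$ \cite{Loo77}, which for $\calX(p,q)$ is $\det(1-W^*Z)$. It has the form $1+N_1+\dots+N_r$, where $N_j$ is a polynomial homogeneous of degree $j$ both in $z$ and in $\bar w$. It satisfies $N(w,z)=\overline{N(z,w)}$ and has no zeros on $\calD\times\Dbar$. Hence, for $z,w\in\Dbar$ and $s\in\C$, we can write
\[
N(sz,w)=\prod_{j=1}^r\bigl(1-s\lambda_j(z,w)\bigr),\qquad|\lambda_j(z,w)|\leq1 .
\]
The unordered tuple $(\lambda_j)$ is norm continuous, and replacing $(z,w)$ with $(sz,s'w)$ multiplies it by $s\overline{s'}$. If $z$ or $w$ lies in $\calD$, then all $|\lambda_j|<1$. We call $z$ and $w$ \emph{transverse} if $N(z,w)\neq0$.

\subsection{The Bergman cocycle on the closed domain}\label{sec_bergman}

For $z,w\in\Dbar$, let $k(z,w)$ be the number of indices $j$ with $\lambda_j(z,w)=1$. Taking arguments in $(-\pi/2,\pi/2)$, define
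\begin{align*}
\alpha(z,w)&=\sum_{j:\,\lambda_j\neq1}\arg\bigl(1-\lambda_j(z,w)\bigr),\\
\beta(z_0,z_1,z_2)&=\frac2\pi\bigl(\alpha(z_0,z_1)+\alpha(z_1,z_2)+\alpha(z_2,z_0)\bigr).
\end{align*}
By Domic--Toledo and Clerc--{\O}rsted \cite{DT87,CO03}, on $\calD^3$ the number $\pi\beta$ is the integral of the K\"ahler form over a geodesic triangle with the given vertices, and $|\beta|\leq r$. In particular $\beta$ is $H$-invariant on $\calD^3$. This also holds for $\calX(p,\infty)$, where the origin and any three points lie in a standard $\calX(p,q)$ with $q<\infty$. On $\calS^3$ the function $\beta$ is Clerc's radial extension \cite{Cle07}. We need it on all of $\Dbar^3$.

\begin{lemma}\label{lem_beta}
The function $\beta:\Dbar^3\to[-r,r]$ is Borel, alternating and $H$-invariant, and it satisfies the cocycle identity everywhere. If $\beta(z_0,z_1,z_2)=r$, then the three points are pairwise transverse.
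\end{lemma}

\begin{proof}
The function $\alpha$ is antisymmetric and $\alpha(z,w)=\lim_{s\uparrow1}\alpha(sz,sw)$. Thus $\beta$ is an alternating Borel cocycle bounded by $r$.

Fix $(z,w)\in\Dbar^2$, put $k=k(z,w)$, and let $(z',w')\in\calD^2$ tend to $(z,w)$ in norm. Exactly $k$ of the numbers $\lambda_j(z',w')$ tend to $1$, and each contributes less than $\pi/2$ in absolute value to $\alpha(z',w')$. The contribution of the others tends to $\alpha(z,w)$. Choosing $(z',w')=(se^{\mp i\epsilon}z,sw)$, and letting first $s\uparrow1$ and then $\epsilon\downarrow0$, we see that
\[
\limsup\alpha(z',w')=\alpha(z,w)+\frac{k\pi}2,\qquad\liminf\alpha(z',w')=\alpha(z,w)-\frac{k\pi}2 .
\]
So $\alpha(z,w)$ is the mean of the upper and lower limits. Let $g\in H$ and $o=g^{-1}0$. On $\calD^2$, the equality $\beta(0,gz,gw)=\beta(o,z,w)$ reads
\[
\alpha(gz,gw)=\alpha(z,w)+\alpha(o,z)-\alpha(o,w).
\]
Since $\alpha(o,\cdot)$ is continuous on $\Dbar$, this identity passes to upper and lower limits, and hence to $\Dbar^2$. This proves invariance.

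Suppose that $\beta(z_0,z_1,z_2)=r$ and put $k_{ij}=k(z_i,z_j)$. Then
\[
r\geq\lim_{\epsilon\downarrow0}\beta(z_0,e^{i\epsilon}z_1,e^{2i\epsilon}z_2)=r+k_{01}+k_{12}-k_{20}.
\]
Adding the three cyclic versions of this inequality gives $k_{01}+k_{12}+k_{20}\leq0$.
\end{proof}

A triple with $\beta=r$ is called \emph{maximal}. For $\calX=\Hn$, the restriction of $\beta$ to $B^3$ is the Cartan invariant $c$, which is smooth on $B^{(3)}$. Recall that a \emph{chain} is the boundary of a complex geodesic, and that two distinct points of $B$ lie on a unique chain. We have $c=1$ exactly on the positively oriented triples of distinct points on a chain. We call these \emph{positive chain triples}; they form a single $G$-orbit.

\subsection{Siegel coordinates and maximal triples}\label{sec_siegel}

We recall the unbounded realization of $\calX$ based at a point $\xi\in\calS$ \cite{KW65,Loo77,FK94}. It involves a simple Euclidean Jordan algebra $J$ of rank $r$, with unit $\mathbf e$, trace $\tr$ and determinant $\det$. We write $h>0$ and $h\geq0$ for membership in its open and closed positive cones. It also involves a complex Hilbert space $V$ and a Hermitian map $\Phi:V\times V\to J\otimes\C$ with $\Phi(u,u)\geq0$ and $\tr\Phi(u,u')=\langle u,u'\rangle$. The space $\calX$ is of tube type exactly when $V=0$. The following properties hold.

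\begin{itemize}
\item[(S1)] The Cayley transform is a biholomorphism from $\calD$ to the domain $\{(u,w)\in V\times(J\otimes\C):\Ima w>\Phi(u,u)\}$. It extends to a homeomorphism from the set of points of $\Dbar$ transverse to $\xi$ onto the closure of this domain. The points of $\calS$ transverse to $\xi$ become the points
\[
[u,h]\coloneqq(u,h+i\Phi(u,u)),\qquad u\in V,\ h\in J.
\]
The curve $s\mapsto(0,i\exp(s)\mathbf e)$ is a geodesic tending to $\xi$.
\item[(S2)] The stabilizer of $\xi$ in $H$ contains the translations
\[
(u,w)\mapsto\bigl(u+u_0,\,w+h_0+2i\Phi(u,u_0)+i\Phi(u_0,u_0)\bigr),\qquad u_0\in V,\ h_0\in J,
\]
and a group of linear maps $(u,w)\mapsto(g_1u,g_2w)$ acting transitively on the open cone of $J$.
\item[(S3)] Up to a factor $j(u,w)\overline{j(u',w')}$, with $j$ holomorphic and nowhere zero, the generic norm becomes $\det K$, where
\[
K\bigl((u,w),(u',w')\bigr)=-i(w-\overline{w'})-2\Phi(u,u').
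\]
In particular the metric is a universal constant times the Levi form of the function $-\log\det(\Ima w-\Phi(u,u))$.
\end{itemize}

For $\calX(p,q)$, including $q=\infty$, this is just a change of basis. Write
\begin{equation}\label{eq_witt}
\C^{p,q}=\C^p\oplus\calK\oplus\C^p,\qquad Q(a,v,a')=\Ima\langle a',a\rangle-|v|^2,
\end{equation}
with $\xi$ as the last summand. Then $J$ is the space of Hermitian $p\times p$ matrices, $V=\Hom(\C^p,\calK)$, $\Phi(u,u')=(u')^*u$, and $(u,w)$ is the plane $\{(a,ua,wa):a\in\C^p\}$.

Let $\eta=[u,h]$ and $\eta'=[u',h']$ be transverse. Then $K(\eta,\eta')=P+i\Delta$, where
\begin{equation}\label{eq_PDelta}
P=\Phi(u-u',u-u'),\qquad\Delta=h'-h-2\Ima\Phi(u,u').
\end{equation}
The factors $j$ cancel in the cyclic sum defining $\beta$. Letting the first vertex tend to $\xi$ along the geodesic of (S1), we obtain
\begin{equation}\label{eq_beta_siegel}
\beta(\xi,\eta,\eta')=\frac2\pi\arg\det(P+i\Delta).
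\end{equation}
Here $\arg\det$ is the continuous branch on $\{P\geq0,\ \det(P+i\Delta)\neq0\}$ which vanishes for $\Delta=0$. On this set, for $0<\epsilon<\pi/2$,
\begin{equation}\label{eq_angle}
\arg\det(P+i\Delta)>\frac{r\pi}2-\epsilon\quad\Longrightarrow\quad\Delta\geq(\cot\epsilon)P .
\end{equation}
Indeed, by continuity we may assume $P>0$, and by applying an automorphism of the cone we may assume $P=\mathbf e$. Then the argument is the sum of the arctangents of the $r$ eigenvalues of $\Delta$, so each arctangent exceeds $\pi/2-\epsilon$.

\begin{lemma}\label{lem_maximal}
Let $(\xi,\eta,\eta')\in\calY^3$ be maximal. Then the three points lie in $\calS$, and in Siegel coordinates at $\xi$ we have $\eta=[u,h]$ and $\eta'=[u,h']$ with $h'>h$. If $\calX=\calX(p,q)$ with $q\leq\infty$, the subspace $\xi+\eta$ has signature $(p,p)$ and contains $\eta'$.
\end{lemma}

\begin{proof}
Assume first that the points lie in $\calS$. They are pairwise transverse by Lemma \ref{lem_beta}. By \eqref{eq_beta_siegel} we can apply \eqref{eq_angle} with any $\epsilon$, so $P=0$ and $\Delta\geq0$. Hence $u=u'$, and $\Delta=h'-h$ is invertible by transversality. The last assertion can be read from \eqref{eq_witt}.

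It remains to show that a maximal triple $(Z_0,Z_1,Z_2)$ in the closure of $\calX(p,\infty)$ consists of isotropic planes. Add to $\calH_-$ three orthogonal copies of $\C^p$, indexed by $0,1,2$. Let $\widetilde Z_i$ be the sum of $Z_i$ and of the map $(1-Z_i^*Z_i)^{1/2}$ into the $i$-th copy. The $\widetilde Z_i$ are isometries, and $\widetilde Z_j^*\widetilde Z_i=Z_j^*Z_i$ for $i\neq j$. So they form a maximal triple of isotropic planes. By the first part, each of these planes lies in the sum of the other two. Projecting to the $i$-th copy gives $1-Z_i^*Z_i=0$.
\end{proof}

\subsection{Bounded cohomology and the Toledo invariant}\label{sec_toledo}

We use the following results of Burger and Monod \cite{BM02,Mon01}. For an amenable $\Gamma$-space $T$, the complex $\Linf(T^{\bullet+1})^\Gamma$ computes $\Hb^\bullet(\Gamma;\R)$. Any $\Gamma$-morphism between two such resolutions which extends the identity of $\R$ induces the canonical isomorphism. Let $\calZ$ be the space of alternating cocycles in $\Linf(B^3)$, with the action $gb=b\circ g^{-1}$. Since $B$ is amenable and doubly ergodic, there are isometric identifications
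\[
\Hb^2(\Gamma;\R)=\calZ^\Gamma,\qquad\Hcb^2(G;\R)=\calZ^G=\R c ,
\]
and $c$ represents the bounded K\"ahler class of $G$. Let $\calF\subset G$ be a Borel fundamental domain for $\Gamma\backslash G$, with Haar measure normalized to have mass one. The \emph{transfer map} sends $b\in\calZ^\Gamma$ to $\int_\calF g^{-1}b\,dg$.

A \emph{measurable cocycle} is a measurable map $\sigma:\Gamma\times\Omega\to H$ with $\sigma(\gamma\gamma',\omega)=\sigma(\gamma,\gamma'\omega)\sigma(\gamma',\omega)$ almost everywhere. The cocycles \emph{cohomologous} to it are those of the form $\sigma^F(\gamma,\omega)=F(\gamma\omega)^{-1}\sigma(\gamma,\omega)F(\omega)$, with $F:\Omega\to H$ measurable. A \emph{boundary map} into an $H$-space is a measurable map $\phi$ on $B\times\Omega$ with $\phi(\gamma x,\gamma\omega)=\sigma(\gamma,\omega)\phi(x,\omega)$ almost everywhere.

\begin{defn}[{\cite{SS22,SS25}}]
The pullback of the bounded K\"ahler class along $\sigma$ is the class in $\Hb^2(\Gamma;\R)$ of
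\begin{equation}\label{eq_pullback}
(\gamma_0,\gamma_1,\gamma_2)\mapsto\int_\Omega\beta\bigl(\sigma(\gamma_0^{-1},\omega)^{-1}o,\,\sigma(\gamma_1^{-1},\omega)^{-1}o,\,\sigma(\gamma_2^{-1},\omega)^{-1}o\bigr)\,d\mu(\omega),
\end{equation}
where $o\in\calX$. Its transfer equals $t_\sigma c$ for a number $t_\sigma\in[-r,r]$, the \emph{Toledo invariant}. The cocycle is \emph{maximal} if $t_\sigma=r$.
\end{defn}

The pullback does not depend on $o$, and it is the same for cohomologous cocycles.

Chain triples form a null set when $n\geq2$. To reach them we use an argument of Bucher, in the form given by Pozzetti \cite[Section 2]{Poz15}.

\begin{lemma}\label{lem_null}
Let $D:B^3\to\R$ be an alternating Borel function which satisfies the cocycle identity everywhere and vanishes almost everywhere. Then $D$ vanishes on almost every positive chain triple. If $D$ is $G$-invariant, it vanishes on $B^{(3)}$.
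\end{lemma}

\begin{proof}
Call $(x,y)$ good if $D(x,y,w)=0$ for almost every $w$. Almost every pair is good. The identity
\begin{equation}\label{eq_cocycle}
D(x,y,z)=D(x,y,w)+D(y,z,w)+D(z,x,w)
\end{equation}
shows that $D$ vanishes on any triple whose pairs are good. Since $G$ is transitive on $B^{(2)}$, the three projections from the manifold of positive chain triples to $B^{(2)}$ are submersions. This gives the first claim. In the invariant case every pair in $B^{(2)}$ is good.
\end{proof}

The next proposition is a measure-valued version of the formula of Burger and Iozzi \cite{BI02,BI08}, which was adapted to cocycles in \cite{MS22}.

\begin{prop}\label{prop_formula}
Every measurable cocycle $\sigma:\Gamma\times\Omega\to H$ has a Borel boundary map $(x,\omega)\mapsto\nu_{x,\omega}$ into $\Prob(\calY)$. The functions
\[
b_\omega(x,y,z)=\int_{\calY^3}\beta\;d(\nu_{x,\omega}\otimes\nu_{y,\omega}\otimes\nu_{z,\omega})
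\]
satisfy, for every $(x,y,z)\in B^{(3)}$,
\begin{equation}\label{eq_formula}
\int_\calF\int_\Omega b_\omega(gx,gy,gz)\,d\mu(\omega)\,dg=t_\sigma\,c(x,y,z).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem_compact}, $\sigma$ gives a strongly measurable cocycle of isometries of the separable Banach space $C(\calY)$. The $\Gamma$-space $B\times\Omega$ is amenable \cite[Section 4.3]{Zim84}, so $\nu$ exists by the definition of amenability.

The disjoint union $T=\Gamma\sqcup B$ is an amenable $\Gamma$-space. Extend $\nu$ equivariantly to $T\times\Omega$ by letting $\nu_{\gamma,\omega}$ be the Dirac mass at $\sigma(\gamma^{-1},\omega)^{-1}o$. By Lemma \ref{lem_beta}, integrating $\beta$ against these measures and then over $\Omega$ gives an invariant cocycle in $\Linf(T^3)$. Its restrictions to $\Gamma^3$ and $B^3$ are \eqref{eq_pullback} and $\int_\Omega b_\omega\,d\mu$. Restriction is a morphism of resolutions, so these represent the same class. Hence \eqref{eq_formula} holds almost everywhere.

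For each fixed triple, the inner integral in \eqref{eq_formula} is an essentially left $\Gamma$-invariant function of $g\in G$. Since $G$ is unimodular, the left hand side is a $G$-invariant function on $B^3$. It is also an alternating cocycle everywhere, and we conclude by Lemma \ref{lem_null}.
\end{proof}

\subsection{Proof of existence and of finite reducibility}\label{sec_proof_boundary}

We first explain how the twisting maps will be chosen.

\begin{oss}\label{rem_selection}
By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95}, a Borel subset of the product of $\Omega$ with a Polish space, all of whose sections over $\Omega$ are non-empty, contains the graph of a $\mu$-measurable map. In infinite dimension we apply this to the group $\Un_c$ of elements of $\Un(p,\infty)$ which differ from the identity by a compact operator. This group is Polish for the norm topology. Every isometry between two finite dimensional non-degenerate subspaces extends to an element of $\Un_c$, by Witt's theorem in a finite dimensional subspace containing both of them and $\C^p$.
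\end{oss}

\begin{proof}[Proof of Theorem \ref{thm_boundary}]
Evaluate \eqref{eq_formula} at a positive chain triple. Since $t_\sigma=r$ and $\beta\leq r$, for almost every $\omega$ we have $b_\omega=r$ on almost every positive chain triple. Fix such an $\omega$ and drop it from the notation. For almost every positive chain triple $(x,y,z)$, the measure $\nu_x\otimes\nu_y\otimes\nu_z$ is concentrated on maximal triples. By Lemma \ref{lem_maximal}, $\nu_x(\calS)=1$ for almost every $x$.

Let $C$ be a chain and $x\in C$, and identify $C\setminus\{x\}$ with $\R$, preserving orientations. By Fubini's theorem, for almost every such pair $(C,x)$ there is $\xi\in\calS$ with the following property: for almost every $s<t$, the triple $(\xi,\eta,\eta')$ is maximal for $\nu_s\otimes\nu_t$-almost every $(\eta,\eta')$. Use Siegel coordinates $[u,h]$ at $\xi$. By Lemma \ref{lem_maximal}, the coordinate $u$ is $\nu_s$-essentially constant for almost every $s$. Moreover, if $\ell$ is a linear form which is positive on the open cone of $J$, then
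\[
\operatorname*{ess\,sup}_{\nu_s}\ell(h)\leq\operatorname*{ess\,inf}_{\nu_t}\ell(h)\qquad\text{for almost every }s<t .
\]
So, for each rational $a$, the set of $s$ such that $\ell(h)-a$ takes both signs with positive $\nu_s$-probability is null. It follows that $\ell(h)$ is $\nu_s$-essentially constant for almost every $s$. Finitely many such forms span the dual of $J$, so almost every $\nu_s$ is a Dirac mass. Therefore $\nu_{x,\omega}=\delta_{\phi(x,\omega)}$ almost everywhere, for a boundary map $\phi:B\times\Omega\to\calS$.

Now let $H=\PU(p,\infty)$. The hypothesis of \cite[Theorem 3]{SS25} has just been verified, but we can also conclude directly. For $n\geq2$ the assertion is contained in Theorem \ref{thm_rigidity}, whose proof uses only the existence of $\phi$. Let $n=1$. By Lemma \ref{lem_maximal}, for almost every $(x,y,\omega)$ the space $\phi(x,\omega)+\phi(y,\omega)$ has signature $(p,p)$ and contains $\phi(z,\omega)$ for almost every $z$. Comparing dimensions, it is almost surely a subspace $E_\omega$ independent of $(x,y)$. Hence $\sigma(\gamma,\omega)E_\omega=E_{\gamma\omega}$. By Fubini's theorem a single pair $(x,y)$ computes $E_\omega$ for almost every $\omega$, so this family is measurable. Remark \ref{rem_selection} gives a measurable $F:\Omega\to\Un_c$ with $F(\omega)\C^{p,p}=E_\omega$, and $\sigma^F$ preserves $\calX(p,p)$.
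\end{proof}

\section{Rigidity of the Cartan cocycle}\label{sec_cartan}

In this section we prove Theorem \ref{thm_cartan}. We assume $n\geq2$ and fix a $G$-invariant probability measure $m$ on $\calZ_1$ with barycenter $c$. The space $\calZ_1$ is compact and metrizable, and $G$ acts on it continuously. We first give a criterion for signed measures on $\calZ_1$ to be $G$-invariant. We then build from $m$ a family of measures satisfying it.

\subsection{An invariance criterion}\label{sec_criterion}

The group $G$ acts on the real Banach algebra $C(\calZ_1)$ by $g\psi=\psi\circ g^{-1}$. Let $\calA$ be the set of smooth vectors. It is a dense invariant subalgebra, on which $\frg=\mathfrak{su}(n,1)$ acts by the derivations $U\psi=\frac{d}{dt}\big|_{t=0}\exp(tU)\psi$. A finite signed measure $\Lambda$ is invariant under $\exp(\R U)$ if and only if $\Lambda(U\psi)=0$ for all $\psi\in\calA$. The elements $U$ with this property form a Lie subalgebra.

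Realize $\frg$ using the form $2\operatorname{Re}(a\overline{a'})-|v|^2$ on $\C\oplus\C^{n-1}\oplus\C$. The element $E=\operatorname{diag}(1,0,-1)$ gives the decomposition
\[
\frg=\frg_{-2}\oplus\frg_{-1}\oplus\frg_0\oplus\frg_1\oplus\frg_2
\]
into eigenspaces of $\ad E$. We have $\frg_1=\{X_v:v\in\C^{n-1}\}$ and $\frg_{\pm2}=\R Z_\pm$, where
\[
X_v=\begin{pmatrix}0&v^*&0\\0&0&v\\0&0&0\end{pmatrix},\qquad
Z_+=\begin{pmatrix}0&0&i\\0&0&0\\0&0&0\end{pmatrix},\qquad
Z_-=\begin{pmatrix}0&0&0\\0&0&0\\i&0&0\end{pmatrix}.
\]
Let $x_0,y_0\in B$ be the first and last coordinate lines. The spaces $\frg_j$ fix $x_0$ for $j\geq0$, and they fix $y_0$ for $j\leq0$. Let $W$ be the subgroup generated by $\exp(\R Z_\pm)$. It contains $a_t=\exp(tE)$ and preserves the chain through $x_0$ and $y_0$.

\begin{lemma}\label{lem_generation}
A subalgebra $\frl\subset\frg$ containing $Z_+$, $Z_-$ and a real hyperplane of $\frg_1$ is equal to $\frg$.
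\end{lemma}

\begin{proof}
Matrix multiplication gives $(\ad X_v)^3Z_-=3|v|^2X_{iv}$. Thus $\{v:X_v\in\frl\}$ is a complex subspace of real codimension at most one, and so $\frg_1\subset\frl$. Then $\frg_{-1}=[Z_-,\frg_1]\subset\frl$. The subalgebra generated by $\frg_{\pm1}$ and $\frg_{\pm2}$ is an ideal, and $\frg$ is simple.
\end{proof}

The proof of the next statement is a variant of Hopf's argument for the ergodicity of the geodesic flow. The dynamics of $W$ also appears, through Ratner's theorems, in \cite{KM17}.

\begin{prop}\label{prop_criterion}
Let $X\mapsto\Lambda_X$ be a real linear map from $\frg_1$ to the space of $W$-invariant finite signed measures on $\calZ_1$. Suppose that
\begin{equation}\label{eq_codazzi}
\Lambda_{X'}(X\psi)=\Lambda_X(X'\psi)\qquad\text{for all }X,X'\in\frg_1,\ \psi\in\calA .
\end{equation}
Then every $\Lambda_X$ is $G$-invariant.
\end{prop}

\begin{proof}
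Choose a real basis $X_1,\dots,X_d$ of $\frg_1$. Put $\lambda=\sum_i|\Lambda_{X_i}|$ and write $\Lambda_{X_i}=s_i\lambda$. The measure $\lambda$ and the functions $s_i\in\Linf(\lambda)$ are $W$-invariant, and $\sum_i|s_i|=1$. Set $D_{ij}=s_jX_i-s_iX_j$. Then \eqref{eq_codazzi} says that $\int D_{ij}\psi\,d\lambda=0$ for all $\psi\in\calA$.

For $\chi\in\calA$ and $R>0$, consider $\chi_R=\frac1R\int_0^Ra_t\chi\,dt\in\calA$. Since $X_i(a_t\chi)=e^{-t}a_t(X_i\chi)$, we have $\|X_i\chi_R\|_\infty\leq\|X_i\chi\|_\infty/R$. By the mean ergodic theorem $\chi_R\to\Pi\chi$ in $\mathrm L^2(\lambda)$, where $\Pi$ is the orthogonal projection onto the functions invariant under all $a_t$. Letting $R\to\infty$ in
\[
0=\int D_{ij}(\chi_R\psi)\,d\lambda=\int\chi_R\,D_{ij}\psi\,d\lambda+\int\psi\,D_{ij}\chi_R\,d\lambda
\]
gives $\int(\Pi\chi)D_{ij}\psi\,d\lambda=0$. By density this holds for every $\chi\in\mathrm L^2(\lambda)$. In particular, writing $s=(s_1,\dots,s_d)$,
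\begin{equation}\label{eq_localized}
\int(\varphi\circ s)\,D_{ij}\psi\,d\lambda=0
\end{equation}
for every bounded Borel function $\varphi$ on $\R^d$.

Disintegrate $\lambda$ along $s$, as $\lambda=\int\lambda_\theta\,d(s_*\lambda)(\theta)$. Almost every $\lambda_\theta$ is invariant under a countable dense subgroup of $W$, by uniqueness of the disintegration, and hence under $W$. The space $\calA$ is separable for the norm $\|\psi\|_\infty+\sum_i\|X_i\psi\|_\infty$. Applying \eqref{eq_localized} to a countable dense set, we find that for almost every $\theta$
\[
\lambda_\theta\bigl((\theta_jX_i-\theta_iX_j)\psi\bigr)=0\qquad\text{for all }i,j\text{ and all }\psi\in\calA .
\]
Since $\theta\neq0$, the vectors $\theta_jX_i-\theta_iX_j$ span a hyperplane of $\frg_1$. By Lemma \ref{lem_generation}, almost every $\lambda_\theta$ is $G$-invariant. So is $\Lambda_{X_i}=\int\theta_i\lambda_\theta\,d(s_*\lambda)(\theta)$.
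\end{proof}

\subsection{Smooth averages of cocycles}\label{sec_smooth}

For $\psi\in C(\calZ_1)$ we define the weak-$*$ integral
\[
b_\psi=\int_{\calZ_1}\psi(b)\,b\;dm(b)\in\calZ .
\]
Invariance of $m$ gives $b_{g\psi}=gb_\psi$. Every $b\in\calZ_1$ satisfies $1-b\geq0$, and the integral of $1-b$ is $1-c$. Therefore
\begin{equation}\label{eq_domination}
|b_\psi-m(\psi)|\leq\|\psi\|_\infty\,(1-c)
\end{equation}
almost everywhere on $B^3$. We obtain regularity by integrating out one variable, a device also used by Hartnick and Ott \cite{HO15}.

\begin{lemma}\label{lem_smooth}
For $\psi\in\calA$ there is a smooth antisymmetric function $F_\psi$ on $B^{(2)}$ such that, almost everywhere,
\begin{equation}\label{eq_primitive}
b_\psi(x,y,z)=F_\psi(x,y)+F_\psi(y,z)+F_\psi(z,x).
\end{equation}
\end{lemma}

\begin{proof}
View $\mathrm L^1(B)$ as the space of absolutely continuous measures, and consider
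\[
I:C(\calZ_1)\times\mathrm L^1(B)\to\Linf(B^2),\qquad I(\psi,\nu)(x,y)=\int_Bb_\psi(x,y,w)\,d\nu(w).
\]
This map is bilinear, bounded and $G$-equivariant. Let $\nu_0$ be the round probability measure and set $F_\psi=I(\psi,\nu_0)$. Integrating the cocycle identity \eqref{eq_cocycle} gives \eqref{eq_primitive}. Both $\psi$ and $\nu_0$ are smooth vectors, so $g\mapsto gF_\psi$ is smooth for the norm of $\Linf(B^2)$. Hence all iterated distributional derivatives of $F_\psi$ along the vector fields of $\frg$ are bounded. These fields span the tangent spaces of $B^{(2)}$, so $F_\psi$ is smooth there by the Sobolev embedding theorem.
\end{proof}

From now on $\psi\in\calA$, and $b_\psi$ denotes the smooth function \eqref{eq_primitive} on $B^{(3)}$. By continuity \eqref{eq_domination} holds at every point of $B^{(3)}$. Let $d_1$ and $d_2$ be the differentials in the first and second variable, and consider the closed $2$-form
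\[
\Theta_\psi=d(d_2F_\psi)
\]
on $B^{(2)}$. It vanishes on pairs of vectors tangent to the same factor. For $v\in T_xB$, $w\in T_yB$ and any $z\neq x,y$, Equation \eqref{eq_primitive} gives
\begin{equation}\label{eq_mixed}
\Theta_\psi\bigl((v,0),(0,w)\bigr)=\partial_v\partial_wF_\psi(x,y)=\partial_v\partial_wb_\psi(x,y,z).
\end{equation}
In particular $g^*\Theta_\psi=\Theta_{g^{-1}\psi}$.

\begin{lemma}\label{lem_theta}
The forms $\Theta_\psi$ have the following properties.
\begin{itemize}
\item[(i)] At a point $(x,y)$, the kernel of $\Theta_\psi$ contains the vectors $(v,0)$ and $(0,w)$ with $v,w$ tangent to the chain through $x$ and $y$.
\item[(ii)] The norm of $\Theta_\psi$ at $(x_0,y_0)$ is at most a constant times $\|\psi\|_\infty$.
\item[(iii)] If $\Theta_\psi=0$, then $b_\psi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq_domination}, the two functions $\|\psi\|_\infty(1-c)\pm(b_\psi-m(\psi))$ are non-negative and vanish at positive chain triples. At such a triple we thus have $db_\psi=0$ and, for every tangent vector $\zeta$,
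\[
|\Hess b_\psi(\zeta,\zeta)|\leq\|\psi\|_\infty\,|\Hess c(\zeta,\zeta)| .
\]
Apply this at a positive chain triple $(x_0,y_0,z_0)$. Polarization and \eqref{eq_mixed} give (ii).

Since $b_\psi$ is alternating, $db_\psi$ vanishes at every triple of distinct points on a chain. By \eqref{eq_primitive},
\begin{equation}\label{eq_first}
d_1b_\psi(x,y,z)=d_1F_\psi(x,y)-d_1F_\psi(x,z).
\end{equation}
So $d_1F_\psi(x,y)$ stays constant when $y$ moves along a chain through $x$. This proves (i) for $(0,w)$, and the case of $(v,0)$ is symmetric.

If $\Theta_\psi=0$, then $d_1F_\psi(x,y)$ does not depend on $y\in B\setminus\{x\}$. By \eqref{eq_first} and alternation, $db_\psi=0$ everywhere. As $\dim B\geq3$, the manifold $B^{(3)}$ is connected. Thus $b_\psi$ is constant and alternating, hence zero.
\end{proof}

\subsection{Proof of the rigidity of the Cartan cocycle}

\begin{proof}[Proof of Theorem \ref{thm_cartan}]
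Let $\widetilde\Theta_\psi$ be the pullback of $\Theta_\psi$ under the submersion $G\to B^{(2)}$, $g\mapsto(gx_0,gy_0)$. For $U,V\in\frg$, let $\Lambda_{U,V}(\psi)$ be its value on $(U,V)$ at the identity. By Lemma \ref{lem_theta}(ii), the functional $\Lambda_{U,V}$ extends from $\calA$ to a finite signed measure on $\calZ_1$. By Lemma \ref{lem_theta}(i), and since $\Theta_\psi$ vanishes on each factor,
\begin{equation}\label{eq_vanishing}
\Lambda_{U,V}=0\quad\text{if }U\in\frg_{-2}\oplus\frg_0\oplus\frg_2,\ \text{ or }U,V\in\frg_1,\ \text{ or }U,V\in\frg_{-1}.
\end{equation}
Viewing $U,V$ as left invariant vector fields, equivariance gives
\begin{equation}\label{eq_left}
\widetilde\Theta_\psi(U,V)(g)=\Lambda_{U,V}(g^{-1}\psi).
\end{equation}
Hence the equation $d\widetilde\Theta_\psi(T,U,V)=0$ at the identity reads
\begin{equation}\label{eq_closed}
\sum_{\mathrm{cyclic}}\bigl(\Lambda_{U,V}(T\psi)+\Lambda_{[T,U],V}(\psi)\bigr)=0,
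\end{equation}
where the sum is over the cyclic permutations of $(T,U,V)$.

Fix $Y\in\frg_{-1}$ and let $X,X'\in\frg_1$. Take first $(T,U,V)=(Z_\pm,X,Y)$. We have $[Z_+,X]=[Y,Z_-]=0$, $[Y,Z_+]\in\frg_1$ and $[Z_-,X]\in\frg_{-1}$. By \eqref{eq_vanishing} only one term of \eqref{eq_closed} survives, and we get $\Lambda_{X,Y}(Z_\pm\psi)=0$. So $\Lambda_{X,Y}$ is $W$-invariant. Take next $(T,U,V)=(X,X',Y)$. All three brackets have even degree, and \eqref{eq_closed} becomes
\[
\Lambda_{X',Y}(X\psi)=\Lambda_{X,Y}(X'\psi).
\]
By Proposition \ref{prop_criterion}, each $\Lambda_{X,Y}$ is $G$-invariant. By \eqref{eq_vanishing}, so is every $\Lambda_{U,V}$.

Now \eqref{eq_left} shows that $\Theta_{\psi-g\psi}=0$ for all $g\in G$ and $\psi\in\calA$. Lemma \ref{lem_theta}(iii) gives $gb_\psi=b_\psi$, so $b_\psi\in\calZ^G=\R c$. Evaluating \eqref{eq_domination} at a positive chain triple, we find $b_\psi=m(\psi)c$. This means that
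\[
\int_{\calZ_1}\psi(b)\,\langle b-c,\varphi\rangle\,dm(b)=0\qquad\text{for all }\psi\in\calA,\ \varphi\in\mathrm L^1(B^3).
\]
Since $\calA$ is dense in $C(\calZ_1)$ and $\mathrm L^1(B^3)$ is separable, $b=c$ for $m$-almost every $b$.

For the last assertion, represent the class by $b\in\calZ_1\cap\calZ^\Gamma$. Then apply the first assertion to the image of the invariant probability measure of $\Gamma\backslash G$ under $g\mapsto g^{-1}b$.
\end{proof}

\section{Consequences for maximal cocycles}\label{sec_consequences}

We now combine Theorems \ref{thm_boundary} and \ref{thm_cartan}. They will show that the slices of the boundary map pull $\beta$ back to $rc$, so we begin by classifying the maps with this property. We still assume $n\geq2$.

\subsection{Maps preserving the Cartan cocycle}

The following proposition plays the role of the measurable Cartan theorem of \cite{BI08} and of \cite[Theorem 1.6]{Poz15}. Its third step is modelled on the contact equations for maps of the Heisenberg group, as in \cite{KR85}.

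\begin{prop}\label{prop_embedding}
Let $\phi:B\to\calS$ be a measurable map such that
\[
\beta(\phi(x),\phi(y),\phi(z))=r\,c(x,y,z)
\]
for almost every triple. Then $\calX$ is not of tube type, and the Poisson integral of $\phi$ is a maximal embedding $f:\Hn\to\calD$. It extends continuously to the complement of a point in $B$, and the extension agrees with $\phi$ almost everywhere.

If $\calX=\calX(p,q)$ with $q\leq\infty$, there is a linear isometric embedding $\iota:\C^{1,n}\otimes\C^p\to\C^{p,q}$ such that $f(\ell)=\iota(\ell\otimes\C^p)$ for every positive line $\ell$.
\end{prop}

\begin{proof}
We may take $\phi$ to be Borel. By Lemma \ref{lem_null}, it sends almost every positive chain triple to a maximal triple. By Lemma \ref{lem_beta}, it therefore sends almost every pair to a transverse pair.

Choose $x_\infty\in B$ and use Siegel coordinates at $x_\infty$ and at $\phi(x_\infty)$. The points of $B\setminus\{x_\infty\}$ are written $y=[z,t]$, with $z\in\C^{n-1}$ and $t\in\R$. The chains through $x_\infty$ are the lines on which $z$ is constant. Set
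\[
\tau(y,y')=t'-t-2\Ima\langle z,z'\rangle .
\]
By Fubini's theorem, Lemma \ref{lem_maximal} and \eqref{eq_beta_siegel}, almost every $x_\infty$ has the following two properties. First, we have almost everywhere
\[
\phi[z,t]=[u(z),h(z,t)],\qquad h(z,t')>h(z,t)\ \text{ for }t'>t .
\]
Second, let $P(y,y')$ and $\Delta(y,y')$ be the elements \eqref{eq_PDelta} attached to $(\phi(y),\phi(y'))$. Then, for almost every pair,
\begin{equation}\label{eq_arguments}
\arg\det\bigl(P(y,y')+i\Delta(y,y')\bigr)=r\arg\bigl(|z-z'|^2+i\tau(y,y')\bigr).
\end{equation}
Fix such a point $x_\infty$. Put $\kappa=\cot(\pi/4r)$ and write $y\prec y'$ if $\tau(y,y')>\kappa|z-z'|^2$. In that case the right hand side of \eqref{eq_arguments} exceeds $r\pi/2-\pi/4$. So \eqref{eq_angle} gives
\begin{equation}\label{eq_monotone}
\Delta(y,y')\geq P(y,y')\geq0\qquad\text{for almost every }y\prec y' .
\end{equation}

\emph{Step 1: $u$ and $h$ are locally essentially bounded.} Given a compact set, choose points $y_\pm$ such that $y_-\prec y\prec y_+$ for all $y$ in the set. We can choose them so that \eqref{eq_monotone} holds for $(y_-,y)$ and $(y,y_+)$, for almost every such $y$. Write $\phi(y_\pm)=[u_\pm,h_\pm]$. Adding the traces of the two inequalities gives
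\[
|u-u_-|^2+|u-u_+|^2\leq\tr(h_+-h_-)+2(|u_-|+|u_+|)\,|u|,
\]
which bounds $u$. Then $h$ is bounded, because
\[
h_-+2\Ima\Phi(u_-,u)\leq h\leq h_+-2\Ima\Phi(u,u_+).
\]

\emph{Step 2: $u$ is locally Lipschitz.} Let $z,z'$ range over a ball, and let $M$ be an essential bound for $|\tr h|$ over this ball and $t\in[0,1]$. Suppose that $0<\delta=\kappa|z-z'|^2\leq1/3$. If $t''-t>2\delta$, there is an open interval of values $t'$ with $[z,t]\prec[z',t']\prec[z,t'']$. When we add the two corresponding inequalities \eqref{eq_monotone}, the terms $\Ima\Phi$ cancel. For almost every such $(z,z',t,t'')$ we get
\[
2|u(z)-u(z')|^2\leq\tr h(z,t'')-\tr h(z,t).
\]
Sum this over a generic sequence $t_0<\dots<t_l$ in $[0,1]$ with gaps larger than $2\delta$, where $l=\lfloor1/(3\delta)\rfloor\geq1/(6\delta)$. The result is
\[
|u(z)-u(z')|^2\leq6M\kappa\,|z-z'|^2
\]
for almost every pair of nearby points. After a change on a null set, $u$ is locally Lipschitz. As $V$ is a Hilbert space, the directional derivatives $\partial_\zeta u$ exist almost everywhere.

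\emph{Step 3: $h$ is affine in $t$.} For $\zeta\in\C^{n-1}$ and $s\in\R$, put
\[
R_{\zeta,s}[z,t]=[z+\zeta,\ t+s+2\Ima\langle z,\zeta\rangle],
\]
so that $\tau(y,R_{\zeta,s}y)=s$. By \eqref{eq_monotone}, for almost every $(\zeta,s)$ with $s>\kappa|\zeta|^2$,
\[
h(R_{\zeta,s}y)-h(y)-2\Ima\Phi\bigl(u(z),u(z+\zeta)-u(z)\bigr)\geq0\qquad\text{for almost every }y .
\]
The left hand side depends continuously on $(\zeta,s)$ in $\mathrm L^1_{\mathrm{loc}}$, so this holds whenever $s\geq\kappa|\zeta|^2$. Apply it to $(\epsilon\zeta,\kappa\epsilon^2|\zeta|^2)$, divide by $\epsilon$ and let $\epsilon\downarrow0$. With $D_\zeta=\partial_\zeta+2\Ima\langle z,\zeta\rangle\partial_t$, we obtain $D_\zeta h\geq2\Ima\Phi(u,\partial_\zeta u)$ in the sense of distributions. Replacing $\zeta$ with $-\zeta$ gives
\begin{equation}\label{eq_contact}
D_\zeta h=2\Ima\Phi(u,\partial_\zeta u).
\end{equation}
The right hand side does not depend on $t$, and $\partial_t$ commutes with $D_\zeta$. Hence $D_\zeta(\partial_th)=0$ for all $\zeta$. Since $[D_\zeta,D_{\zeta'}]=4\Ima\langle\zeta,\zeta'\rangle\partial_t$ and $n\geq2$, all derivatives of $\partial_th$ vanish. So $\partial_th$ is a constant, and it lies in the open cone because $h$ is strictly increasing in $t$. Composing $\phi$ with a linear map from (S2), we may assume
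\[
h(z,t)=t\,\mathbf e+h_0(z).
\]

\emph{Step 4: $u$ is complex affine and $h_0$ is constant.} For fixed $z\neq z'$, put $a=|z-z'|^2$. The element $P$ does not depend on $t,t'$, and $\Delta=\tau\mathbf e+\Delta_0$ with $\Delta_0\in J$ independent of $t,t'$. By \eqref{eq_arguments}, for almost every $(z,z')$ the polynomial
\[
\tau\mapsto\det(P+i\Delta_0+i\tau\mathbf e)\,(a-i\tau)^r
\]
is real on $\R$. It vanishes to order at least $r$ at $-ia$, hence also at $ia$. Comparing leading terms gives $\det(P+i\Delta_0+i\tau\mathbf e)=(a+i\tau)^r$. The coefficients of $\tau^{r-1}$ then give $\tr P=ra$, that is
\[
|u(z)-u(z')|^2=r\,|z-z'|^2 .
\]
By continuity this holds for all $z,z'$. A similarity of a Euclidean space into a Hilbert space is real affine. After a translation from (S2), which preserves the form of $h$, we may assume $u(z)=Lz$ with $L$ real linear. Now \eqref{eq_contact} reads
\[
\partial_\zeta h_0(z)=2\Ima\Phi(Lz,L\zeta)-2\Ima\langle z,\zeta\rangle\,\mathbf e .
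\]
The right hand side is an antisymmetric bilinear function of $(z,\zeta)$. It is also the Hessian of $h_0$, hence symmetric, and so it vanishes. Thus $h_0$ is constant, and a further translation makes it zero. Taking traces, and using $|Lz|^2=r|z|^2$, we get $\langle Lz,L\zeta\rangle=r\langle z,\zeta\rangle$. This implies $|L(iz)-iLz|^2=0$, so $L$ is complex linear. A Hermitian map is determined by its imaginary part, and we conclude that
\begin{equation}\label{eq_normal}
\phi[z,t]=[Lz,t\,\mathbf e]\ \text{ almost everywhere},\qquad\Phi(Lz,L\zeta)=\langle z,\zeta\rangle\,\mathbf e .
\end{equation}
In particular $V\neq0$, so $\calX$ is not of tube type.

\emph{Step 5: the embedding.} By \eqref{eq_normal}, the formula $f(z,w)=(Lz,w\,\mathbf e)$ defines a holomorphic map between the two Siegel domains. It extends continuously to $B\setminus\{x_\infty\}$, with boundary values $\phi$ almost everywhere. We have
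\[
\det\bigl(\Ima(w\,\mathbf e)-\Phi(Lz,Lz)\bigr)=(\Ima w-|z|^2)^r,
\]
so by (S3) the map $f$ multiplies lengths of curves by $\sqrt r$. It sends each geodesic ending at $x_\infty$ to a translate of the geodesic in (S1). Hence it multiplies by $\sqrt r$ the distance between any two points of such a geodesic.

Undo the normalizations and return to the bounded models. There $f$ is bounded and holomorphic, so it is the Poisson integral of $\phi$. In particular it does not depend on $x_\infty$. The admissible points $x_\infty$ are dense in $B$, so by continuity $f$ multiplies all distances by $\sqrt r$.

For $\calX(p,q)$, use the coordinates \eqref{eq_witt} on both sides and define
\[
\iota\bigl((s,z,s')\otimes v\bigr)=(sv,\,(Lz)v,\,s'v),\qquad v\in\C^p .
\]
By \eqref{eq_normal} we have $(L\zeta)^*(Lz)=\langle z,\zeta\rangle\,\mathrm{Id}$, so $\iota$ preserves the Hermitian forms. It sends $(1,z,w)\otimes\C^p$ to the plane $f(z,w)$.
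\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{thm_rigidity}]
Suppose that $\sigma'(\gamma,\omega)\circ f=f\circ\gamma$ for a maximal embedding $f$. This map sends geodesic triangles to geodesic triangles and multiplies the K\"ahler form by $r$. Computing \eqref{eq_pullback} with $o\in f(\Hn)$ gives $t_\sigma=t_{\sigma'}=r$.

Conversely, let $\sigma$ be maximal. Let $\phi$ be the boundary map constructed in the proof of Theorem \ref{thm_boundary}, and put $\phi_\omega=\phi(\cdot,\omega)$. The cocycles of Proposition \ref{prop_formula} are then $b_\omega=\phi_\omega^*\beta$, and $b_{\gamma\omega}=\gamma b_\omega$ in $\calZ$. So the map
\[
G\times\Omega\to\calZ_1,\qquad(g,\omega)\mapsto\tfrac1r\,g^{-1}b_\omega
\]
descends to $\Gamma\backslash(G\times\Omega)$. This quotient carries a probability measure invariant under right translations by $G$, given by the product measure on $\calF\times\Omega$. Its image is a $G$-invariant probability measure on $\calZ_1$, whose barycenter is $c$ by \eqref{eq_formula}. Theorem \ref{thm_cartan} gives
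\[
\phi_\omega^*\beta=rc\qquad\text{for almost every }\omega .
\]
By Proposition \ref{prop_embedding}, $\calX$ is not of tube type, and the Poisson integrals $f_\omega$ of the slices $\phi_\omega$ form a measurable family of maximal embeddings. Moreover
\begin{equation}\label{eq_equivariance}
f_{\gamma\omega}\circ\gamma=\sigma(\gamma,\omega)\circ f_\omega,
\end{equation}
since both sides are bounded holomorphic maps with the same boundary values almost everywhere.

We claim that $f_\omega=F(\omega)\circ f$ for a fixed maximal embedding $f$ and a measurable map $F:\Omega\to H$. For $H=\PU(p,\infty)$, the last part of Proposition \ref{prop_embedding} shows that the $f_\omega$ lie in one $\Un_c$-orbit, and Remark \ref{rem_selection} applies. Now let $\calX$ be finite dimensional. Choose a sequence $(o_j)$ dense in a metric ball of $\Hn$, and give the set $\mathcal M$ of maximal embeddings the separable metric $\sum_j2^{-j}d(f(o_j),f'(o_j))$. The group $H$ acts isometrically on $\mathcal M$. Its orbits are closed because it acts properly on $\calX$, so $H\backslash\mathcal M$ is a separable metric space. The group $\PU(n,1)$ is generated by transvections, and transvections of a totally geodesic subspace extend to elements of $H$. Hence $f\circ g\in Hf$ for all $f\in\mathcal M$ and $g\in G$. By \eqref{eq_equivariance}, the map $\omega\mapsto Hf_\omega$ is $\Gamma$-invariant. It is essentially constant by ergodicity, and Remark \ref{rem_selection} again gives $F$.

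By \eqref{eq_equivariance}, the cocycle $\sigma'=\sigma^F$ satisfies $\sigma'(\gamma,\omega)\circ f=f\circ\gamma$.

Finally let $H=\PU(p,q)$, and identify $\C^{1,n}\otimes\C^p$ with its image under the embedding $\iota$ attached to $f$. This space has signature $(p,np)$, so $q\geq np$ and its orthogonal complement $\calH'$ is negative definite. Let $g\in\Un(p,q)$ lift $\sigma'(\gamma,\omega)$. It maps $\ell\otimes\C^p$ to $\widetilde\gamma\ell\otimes\C^p$ for every positive line $\ell$, so it preserves $\C^{1,n}\otimes\C^p$ and $\calH'$. On the first summand, $(\widetilde\gamma^{-1}\otimes1)g$ preserves every such $\ell\otimes\C^p$. Apply this to the lines spanned by the vectors of a basis and by their sum, all chosen positive. It follows that $(\widetilde\gamma^{-1}\otimes1)g=1\otimes v$, and $v$ is unitary because $g$ preserves $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_representations}]
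When $\Omega$ is a point, cohomologous cocycles are conjugate representations. So Theorem \ref{thm_rigidity}, with $G=\SU(n,1)$, gives a $\rho$-equivariant maximal embedding $f$. Let $\mathfrak p'$ be the Lie triple system tangent to $f(\Hn)$ at one of its points. The subalgebra $[\mathfrak p',\mathfrak p']\oplus\mathfrak p'$ is identified by $f$ with $\mathfrak{su}(n,1)$. Since $H$ is linear and $\mathrm{SL}(n+1,\C)$ is simply connected, this identification integrates to a homomorphism $\rho_0:\SU(n,1)\to H$ for which $f$ is equivariant. The pointwise stabilizer of $f(\Hn)$ is compact. It acts trivially on $\mathfrak p'$, so it centralizes the image of $\rho_0$. It contains $\rho_1(\gamma)=\rho_0(\gamma)^{-1}\rho(\gamma)$, and hence $\rho_1$ is a homomorphism.
\end{proof}

\begin{oss}
The existence of a maximal embedding does not depend on the lattice. Restricting $\rho_0$ to a torsion-free uniform lattice, we can therefore read the list of possible targets from \cite[Corollary B]{CM17}. If $n\geq2$ and a finite dimensional Hermitian target receives a maximal cocycle, then it is either $\PU(p,q)$ with $q\geq np$, or the adjoint group of type $\mathrm E_{6(-14)}$ with $n=2$.
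\end{oss}

\begin{oss}
Theorem \ref{thm_rigidity} fails for $n=1$, as Teichm\"uller space shows. For $n\geq2$, its converse direction shows that maximality puts no condition on the unitary parts $v$ and $v'$. In particular, finite reducibility cannot be strengthened to triviality of the action on $\calH'$.
\end{oss}

\begin{thebibliography}{BIW10}

\bibitem[BI02]{BI02} M. Burger and A. Iozzi, \emph{Boundary maps in bounded cohomology}, Geom. Funct. Anal. \textbf{12} (2002), 281--292.

\bibitem[BI07]{BI07} M. Burger and A. Iozzi, \emph{Bounded differential forms, generalized Milnor--Wood inequality and an application to deformation rigidity}, Geom. Dedicata \textbf{125} (2007), 1--23.

\bibitem[BI08]{BI08} M. Burger and A. Iozzi, \emph{A measurable Cartan theorem and applications to deformation rigidity in complex hyperbolic geometry}, Pure Appl. Math. Q. \textbf{4} (2008), 181--202.

\bibitem[BIW10]{BIW10} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. \textbf{172} (2010), 517--566.

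\bibitem[BM02]{BM02} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002), 219--280.

\bibitem[Cle07]{Cle07} J.-L. Clerc, \emph{An invariant for triples in the Shilov boundary of a bounded symmetric domain}, Comm. Anal. Geom. \textbf{15} (2007), 147--173.

\bibitem[CM17]{CM17} P.-E. Chaput and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices in exceptional Hermitian Lie groups}, arXiv:1703.08495.

\bibitem[C{\O}03]{CO03} J.-L. Clerc and B. {\O}rsted, \emph{The Gromov norm of the Kaehler class and the Maslov index}, Asian J. Math. \textbf{7} (2003), 269--295.

\bibitem[Cor88]{Cor88} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem[DLP23]{DLP23} B. Duchesne, J. L\'ecureux and M. B. Pozzetti, \emph{Boundary maps and maximal representations on infinite-dimensional Hermitian symmetric spaces}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 140--189.

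\bibitem[DT87]{DT87} A. Domic and D. Toledo, \emph{The Gromov norm of the Kaehler class of symmetric domains}, Math. Ann. \textbf{276} (1987), 425--432.

\bibitem[FK94]{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem[HO15]{HO15} T. Hartnick and A. Ott, \emph{Bounded cohomology via partial differential equations, I}, Geom. Topol. \textbf{19} (2015), 3603--3643.

\bibitem[Kec95]{Kec95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[KM08]{KM08} V. Koziarz and J. Maubon, \emph{Harmonic maps and representations of non-uniform lattices of $\mathrm{PU}(m,1)$}, Ann. Inst. Fourier \textbf{58} (2008), 507--558.

\bibitem[KM17]{KM17} V. Koziarz and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. \textbf{185} (2017), 493--540.

\bibitem[KR85]{KR85} A. Kor\'anyi and H. M. Reimann, \emph{Quasiconformal mappings on the Heisenberg group}, Invent. Math. \textbf{80} (1985), 309--338.

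\bibitem[Kre64]{Kre64} M. G. Krein, \emph{A new application of the fixed-point principle in the theory of operators in a space with indefinite metric}, Dokl. Akad. Nauk SSSR \textbf{154} (1964), 1023--1026.

\bibitem[KW65]{KW65} A. Kor\'anyi and J. A. Wolf, \emph{Realization of hermitian symmetric spaces as generalized half-planes}, Ann. of Math. \textbf{81} (1965), 265--288.

\bibitem[Loo77]{Loo77} O. Loos, \emph{Bounded symmetric domains and Jordan pairs}, Lecture notes, University of California, Irvine, 1977.

\bibitem[Mon01]{Mon01} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem[MS22]{MS22} M. Moraschini and A. Savini, \emph{Multiplicative constants and maximal measurable cocycles in bounded cohomology}, Ergodic Theory Dynam. Systems \textbf{42} (2022); arXiv:1912.09731.

\bibitem[Poz15]{Poz15} M. B. Pozzetti, \emph{Maximal representations of complex hyperbolic lattices into $\mathrm{SU}(m,n)$}, Geom. Funct. Anal. \textbf{25} (2015), 1290--1332.

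\bibitem[SS22]{SS22} F. Sarti and A. Savini, \emph{Superrigidity of maximal measurable cocycles of complex hyperbolic lattices}, Math. Z. \textbf{300} (2022); arXiv:2002.03628.

\bibitem[SS25]{SS25} F. Sarti and A. Savini, \emph{Boundary maps and reducibility for cocycles into the isometries of CAT(0)-spaces}, Groups Geom. Dyn. \textbf{19} (2025), 1013--1040. Statements are numbered as in arXiv:2005.10529.

\bibitem[Tol89]{Tol89} D. Toledo, \emph{Representations of surface groups in complex hyperbolic space}, J. Differential Geom. \textbf{29} (1989), 125--133.

\bibitem[Zim84]{Zim84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
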